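\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\otp}{\operatorname{otp}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\lex}{<_{\mathrm{lex}}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}

\begin{document}

\title[Unbalanced Ramsey theory for $\omega_2$]{Unbalanced Ramsey theory for $\omega_2$ fails at $\omega_1+\omega$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\it 2020 MSC}: 03E02, 03E05, 03E17, 05C63\newline
{\it Key words and phrases.} Unbalanced partition relation, Erd\H{o}s--Rado theorem, highly connected, walks on ordinals, bounding number.}

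\begin{abstract}
We prove in $\ZFC$ that $\omega_2\not\to(\omega_2,\omega_1+\omega)^2$. Thus Todorcevic's theorem that consistently $\omega_1\to(\omega_1,\alpha)^2$ for all $\alpha<\omega_1$ has no counterpart at $\omega_2$, and the Erd\H{o}s--Rado relation $\omega_2\to(\omega_2,\omega_1+1)^2$, a consequence of the continuum hypothesis, can never be extended to the next limit ordinal. More generally, $\mu^{++}\not\to(\mu^{++},\mu^++\mu)^2$ for every infinite cardinal $\mu$. In the witnessing graphs, every vertex set of full size is highly connected apart from a smaller set. The main step is to derive $\kappa^+\not\to(\kappa^+,\kappa+\omega)^2$ from $\mathfrak b_\kappa=\kappa^+$ for an arbitrary regular uncountable $\kappa$.
\end{abstract}
\maketitle

Ramsey's theorem fails at every infinite successor cardinal, and there are two well-studied ways of recovering a part of it while still asking for a monochromatic set of full size. The newer one, due to Bergfalk, Hru\v{s}\'ak and Shelah \cite{BHS} and to Bergfalk \cite{B}, replaces completeness by connectivity. It has been successful at $\omega_2$: the well-connected relation $\omega_2\to_{wc}(\omega_2)^2_\omega$ was shown consistent in \cite{B} and the highly connected relation $\omega_2\to_{hc}(\omega_2)^2_\omega$ in \cite{HSZ}, and Li \cite{Li} has reduced the hypothesis for the second to a weakly compact cardinal. The older way retains completeness, but demands full size in only one of two colors and accepts a set of prescribed order type in the other. It has been entirely successful at $\omega_1$, where Todorcevic \cite{T83} proved it consistent that $\omega_1\to(\omega_1,\alpha)^2$ for every countable $\alpha$. One would like to know whether large cardinals can bring this second kind of Ramsey theory to $\omega_2$ as they have brought the first.

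We show here that they cannot, and that the failure comes at the earliest possible limit ordinal. The continuum hypothesis ($\CH$) gives $\omega_2\to(\omega_2,\omega_1+1)^2$, whereas
$$\omega_2\not\to(\omega_2,\omega_1+\omega)^2$$
is a theorem of $\ZFC$. The corresponding statement holds at every double successor cardinal. The graphs we construct also measure the distance between the two approaches, for their large induced subgraphs are all essentially highly connected, although their complete subgraphs are all short.

Sums such as $\omega_1+\omega$ are ordinal sums. The relation $\nu\to(\nu,\alpha)^2$ asserts that every graph on $\nu$ has an independent set of size $\nu$ or a clique of order type $\alpha$. The letter $\mu$ always stands for an infinite cardinal, and $\kappa$ for a regular uncountable one. For sets of ordinals, $A<B$ means that each element of $A$ is below each element of $B$. For $f,g\in{}^\kappa\kappa$, we write $f<^*g$ if $f(\xi)<g(\xi)$ for all sufficiently large $\xi<\kappa$, and $f\lex g$ if $f\neq g$ and $f(\xi)<g(\xi)$ at the least $\xi$ where the two differ. The \emph{bounding number} $\mathfrak b_\kappa$ is the least size of a $<^*$-unbounded subset of ${}^\kappa\kappa$. By diagonalization, any $\kappa$ many functions are $<^*$-below a single increasing function. Hence $\mathfrak b_\kappa\geq\kappa^+$, and there is always a $<^*$-increasing sequence of length $\kappa^+$.

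The positive result from which the subject starts is the unbalanced Erd\H{o}s--Rado theorem.

\begin{proposition}[\cite{ER}; see also \cite{EHMR}]\label{ER}
If $2^{<\kappa}=\kappa$, then $\kappa^+\to(\kappa^+,\kappa+1)^2$. In particular, $\CH$ implies $\omega_2\to(\omega_2,\omega_1+1)^2$.
\end{proposition}

The published limitations on this relation that are known to us all rest on additional hypotheses. The principal ones are these.

\begin{proposition}\label{known}
Each of the following implies $\omega_2\not\to(\omega_2,\omega_1+2)^2$:
\begin{itemize}
\item the failure of $\CH$ \textup{(Sierpi\'nski \cite{S});}
\item $2^{\omega_1}=\omega_2$ \textup{(Hajnal \cite{H});}
\item the existence of an $\omega_2$-Suslin tree \textup{(Raghavan and Todorcevic \cite{RT}).}
\end{itemize}
\end{proposition}

These hypotheses do not exhaust the possibilities, since all three fail in the model of Laver and Shelah \cite{LS}. Nor can the theorem we are after be proved with a graph whose independent sets have order types bounded below $\omega_2$, provided that the hypotheses of the next result are consistent, as they are relative to large cardinals.

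\begin{proposition}[Foreman and Hajnal \cite{FH}]\label{FH}
If $\CH$ holds and $\omega_1$ carries a normal $\aleph_1$-dense ideal, then $\omega_2\to(\alpha,\omega_1^2+1)^2$ for every $\alpha<\omega_2$.
\end{proposition}

Our graphs will lack large independent sets for a strong reason.

\begin{definition}
A graph on $\kappa^+$ is \emph{pervasive} if for all $X,Y\subseteq\kappa^+$ of size $\kappa^+$ it has an edge with one end in $X$ and the other in $Y$.
\end{definition}

Taking $X=Y$ shows that a pervasive graph has no independent set of size $\kappa^+$. The notion is the hereditary form of the one studied in \cite{BHS}, where a graph of size $\kappa^+$ is called \emph{highly connected} if no set of at most $\kappa$ vertices disconnects it. To be precise, a graph on $\kappa^+$ is pervasive if and only if each of its induced subgraphs of size $\kappa^+$ can be made highly connected by discarding at most $\kappa$ vertices. For suppose that the graph is pervasive and $|X|=\kappa^+$. At most $\kappa$ elements of $X$ have fewer than $\kappa^+$ neighbors in $X$, as otherwise we could recursively select an independent set of size $\kappa^+$ from among them. Discard these. After any further deletion of at most $\kappa$ vertices, any two survivors still have neighborhoods of size $\kappa^+$, and an edge joins those neighborhoods. For the converse, shrink $X$ and $Y$ to disjoint sets of size $\kappa^+$ and consider the subgraph induced on their union.

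\begin{theorem}\label{main}
For every infinite cardinal $\mu$ there is a pervasive graph on $\mu^{++}$ with no clique of order type $\mu^++\mu$. Consequently
$$\mu^{++}\not\to(\mu^{++},\mu^++\mu)^2,$$
and in particular $\omega_2\not\to(\omega_2,\omega_1+\omega)^2$.
\end{theorem}

The proof uses one of three graphs, according to the values of $2^\mu$ and $\mathfrak b_{\mu^+}$. The first is Sierpi\'nski's. The second exploits a large bounding number, and the third, which is the heart of the matter, a small one. We isolate two standard tools before turning to the latter two. The first concerns the lexicographic order.

\begin{lemma}\label{lexlemma}
Let $f_\alpha$ $(\alpha<\kappa^+)$ be distinct elements of ${}^\kappa\kappa$.
\begin{enumerate}
\item Suppose that $A\subseteq\kappa^+$ has order type $\kappa$ and that $f_\beta\lex f_\alpha$ whenever $\alpha<\beta$ are in $A$. Then for each $\zeta<\kappa$ the restriction $f_\alpha\restriction\zeta$ is the same for all sufficiently large $\alpha\in A$.
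\item Given two subsets of $\kappa^+$ of size $\kappa^+$, there are a subset $X$ of one of them and a subset $Y$ of the other, both of size $\kappa^+$, such that $f_\beta\lex f_\alpha$ for all $\alpha\in X$ and $\beta\in Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (1) by induction on $\zeta$. On a final segment of $A$ where $f_\alpha\restriction\zeta$ is constant, the ordinals $f_\alpha(\zeta)$ are nonincreasing in $\alpha$, so they are eventually constant. Limit stages are handled by the regularity of $\kappa$.

For (2), note first that $({}^\kappa\kappa,\lex)$ has no strictly monotone sequence of length $\kappa^+$. Indeed, every weakly monotone function from $\kappa^+$ to $\kappa$ is eventually constant, so the induction just given would apply to such a sequence for all $\zeta\leq\kappa$, and would make the sequence itself eventually constant. Let $U$ and $V$ be the given sets, and compare ordinals by comparing the corresponding functions lexicographically. At most $\kappa$ elements of $U$ have at most $\kappa$ predecessors in $U$, since otherwise we could recursively choose a strictly increasing $\kappa^+$-sequence from among them. The same goes for successors. So some $\gamma\in U$ has $\kappa^+$ elements of $U$ on each side of it. One side of $\gamma$ contains $\kappa^+$ elements of $V$. Take these, together with the elements of $U$ on the opposite side.
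\end{proof}

\begin{lemma}[Sierpi\'nski]\label{sierpinski}
If $\mu<\kappa<2^\mu$, then there is a pervasive graph on $\kappa^+$ with no clique of order type $\kappa$.
\end{lemma}

\begin{proof}
Choose $f_\alpha\in{}^\kappa\kappa$ $(\alpha<\kappa^+)$ with distinct restrictions to $\mu$, and join $\alpha<\beta$ when $f_\beta\lex f_\alpha$. Lemma \ref{lexlemma}(1), with $\zeta=\mu$, excludes the cliques, and Lemma \ref{lexlemma}(2) gives pervasiveness.
\end{proof}

The second tool is Todorcevic's method of walks \cite{T87,T07}, of which we need very little. For each nonzero limit $\gamma<\kappa^+$ fix a club $C_\gamma\subseteq\gamma$ of order type $\cf(\gamma)$, and let $C_{\gamma+1}=\{\gamma\}$ for every $\gamma<\kappa^+$. Given $\alpha<\beta<\kappa^+$, the \emph{walk} from $\beta$ to $\alpha$ is the finite sequence $\beta=\beta_0>\beta_1>\dots>\beta_n=\alpha$ defined by $\beta_{i+1}=\min(C_{\beta_i}\setminus\alpha)$. Put
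$$\Tr(\alpha,\beta)=\{\beta_i\mid i<n\}\qquad\text{and}\qquad\rho_1(\alpha,\beta)=\max\{\otp(C_\gamma\cap\alpha)\mid\gamma\in\Tr(\alpha,\beta)\}.$$
Thus $\beta\in\Tr(\alpha,\beta)$. When $\alpha<\gamma$, the set $C_\gamma\cap\alpha$ is a proper initial segment of $C_\gamma$ and so has size less than $\kappa$. In particular $\rho_1(\alpha,\beta)<\kappa$.

\begin{lemma}\label{walks}
Let $\delta<\kappa^+$ have cofinality $\kappa$.
\begin{enumerate}
\item For each $\eta<\kappa$ we have $\rho_1(\alpha,\delta)>\eta$ for all sufficiently large $\alpha<\delta$.
\item For each $\beta\in(\delta,\kappa^+)$ there is an ordinal $\varepsilon(\delta,\beta)<\delta$ such that whenever $\varepsilon(\delta,\beta)<\alpha<\delta$,
$$\Tr(\alpha,\beta)=\Tr(\delta,\beta)\cup\Tr(\alpha,\delta)\qquad\text{and}\qquad\rho_1(\alpha,\beta)=\rho_1(\alpha,\delta).$$
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) holds because $\rho_1(\alpha,\delta)\geq\otp(C_\delta\cap\alpha)$. For (2), each of the finitely many sets $C_\gamma\cap\delta$ with $\gamma\in\Tr(\delta,\beta)$ has size less than $\kappa$, and is therefore bounded in $\delta$. Let $\varepsilon(\delta,\beta)<\delta$ bound them all and satisfy $\otp(C_\delta\cap\varepsilon(\delta,\beta))\geq\rho_1(\delta,\beta)$. If $\varepsilon(\delta,\beta)<\alpha<\delta$, then $C_\gamma\cap\alpha=C_\gamma\cap\delta$ for all $\gamma\in\Tr(\delta,\beta)$. Hence the walk from $\beta$ to $\alpha$ consists of the walk from $\beta$ to $\delta$ followed by the walk from $\delta$ to $\alpha$, and $\rho_1(\alpha,\beta)=\max\{\rho_1(\delta,\beta),\rho_1(\alpha,\delta)\}=\rho_1(\alpha,\delta)$.
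\end{proof}

When the bounding number is large, even the balanced relation fails. Colorings of the following kind originate with Prikry \cite{P}, who forced a polarized version; see \cite{HL} for later developments. Our observation is that a single dominating function does the work of the forcing.

\begin{theorem}\label{large}
Suppose that $\kappa=\mu^+=2^\mu$ and $\mathfrak b_\kappa>\kappa^+$. Then there is a coloring $c:[\kappa^+]^2\to\kappa$ such that
$$\{c(\alpha,\beta)\mid\alpha\in A,\ \beta\in B\}=\kappa$$
whenever $A<B$ are subsets of $\kappa^+$ with $\otp(A)=\kappa$ and $|B|=\mu$.
\end{theorem}

\begin{proof}
Fix a $<^*$-increasing sequence $\langle f_\beta\mid\beta<\kappa^+\rangle$ in ${}^\kappa\kappa$. As $\kappa^\mu=\kappa$, we may list $[\kappa]^\mu$ as $\langle b_\eta\mid\eta<\kappa\rangle$. If $B\in[\kappa^+]^\mu$, then for all sufficiently large $\xi<\kappa$ the values $f_\beta(\xi)$ $(\beta\in B)$ are distinct. There is accordingly a function $g_B:\kappa\to\kappa$ such that
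$$\{f_\beta(\xi)\mid\beta\in B\}=b_{g_B(\xi)}\quad\text{for all sufficiently large }\xi<\kappa.$$
The number of such sets $B$ is $(\kappa^+)^\mu=\kappa^+\cdot\kappa^\mu=\kappa^+<\mathfrak b_\kappa$. Fix $g:\kappa\to\kappa$ with $g_B<^*g$ for all of them.

For each $\xi<\kappa$ there is a function $d_\xi:\kappa\to\kappa$ which takes every value $i\leq\xi$ on every set $b_\eta$ with $\eta\leq g(\xi)$. This is Bernstein's argument: list the relevant pairs $(i,\eta)$ in order type at most $\mu$, and for each in turn give the value $i$ to an element of $b_\eta$ not yet used. Such an element exists because fewer than $\mu$ have been used. The remaining values of $d_\xi$ are arbitrary. For $\alpha<\beta<\kappa^+$ define
$$c(\alpha,\beta)=d_\xi(f_\beta(\xi)),\qquad\text{where }\xi=\rho_1(\alpha,\beta).$$

Let $A$ and $B$ be as in the statement, and let $i<\kappa$. The ordinal $\delta=\sup A$ has cofinality $\kappa$, and by removing the least element of $B$ we may assume that $\delta<\min B$. Since $|B|<\kappa$, Lemma \ref{walks} provides an $\alpha\in A$ above all the ordinals $\varepsilon(\delta,\beta)$ $(\beta\in B)$ for which $\xi=\rho_1(\alpha,\delta)$ is so large that $i\leq\xi$, that $g_B(\xi)<g(\xi)$, and that $\{f_\beta(\xi)\mid\beta\in B\}=b_{g_B(\xi)}$. Then $\rho_1(\alpha,\beta)=\xi$ for every $\beta\in B$, and so
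$$\{c(\alpha,\beta)\mid\beta\in B\}=d_\xi[b_{g_B(\xi)}].$$
This set contains $i$.
\end{proof}

\begin{remark}
If also $2^{<\mu}=\mu$, then $\kappa^+\to(\kappa+\zeta)^2_2$ for every $\zeta<\mu$ (see \cite{BHT}). The size of $B$ in Theorem \ref{large} is therefore the least possible in that case.
\end{remark}

Proposition \ref{FH} shows that no such coloring can be expected when the bounding number is small. Here the two colors must be treated quite differently, and the result requires no cardinal arithmetic at all.

\begin{theorem}\label{small}
Let $\kappa$ be a regular uncountable cardinal with $\mathfrak b_\kappa=\kappa^+$. Then there is a pervasive graph on $\kappa^+$ with no clique of order type $\kappa+\omega$. In particular, $\kappa^+\not\to(\kappa^+,\kappa+\omega)^2$.
\end{theorem}

The nearest precedent is Todorcevic's theorem that $\mathfrak b=\omega_1$ implies $\omega_1\not\to(\omega_1,\omega+2)^2$ \cite{T89}. His graph is built from an unbounded sequence of functions $f_\alpha$. It compares the position of $\alpha$ in an enumeration of $\beta$ with the value of $f_\beta$ at the first place where $f_\alpha$ and $f_\beta$ differ. This works because the tree of initial segments of an unbounded subset of ${}^\omega\omega$ has an infinitely branching node. The analogous statement is false for ${}^{\omega_1}\omega_1$, where a countably branching tree may become wide at a limit level. We keep the idea of such a comparison, but make it at a coordinate $\sigma$ which need not be the place of first difference. The next lemma supplies that coordinate.

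\begin{lemma}\label{unbounded}
Let $\langle f_\alpha\mid\alpha<\kappa^+\rangle$ be a $<^*$-increasing, $<^*$-unbounded sequence of increasing functions in ${}^\kappa\kappa$, and let $X\subseteq\kappa^+$ have size $\kappa^+$.
\begin{enumerate}
\item There are $\sigma<\kappa$ and an unbounded $Z\subseteq\kappa$ such that $\{\alpha\in X\mid f_\alpha(\sigma)=\xi\}$ has size $\kappa^+$ for every $\xi\in Z$.
\item If $Z\subseteq\kappa$ is unbounded and $g:Z\to\kappa$, then $g(\xi)<f_\beta(\xi)$ for some $\xi\in Z$ and $\beta\in X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $\kappa^+$ terms of the sequence are cofinal in it, and hence form a $<^*$-unbounded family.

For (1), write $X_{\sigma,\xi}=\{\alpha\in X\mid f_\alpha(\sigma)=\xi\}$ and $Z_\sigma=\{\xi<\kappa\mid|X_{\sigma,\xi}|=\kappa^+\}$. The union of all the sets $X_{\sigma,\xi}$ of size at most $\kappa$ has size at most $\kappa$. Every other $\alpha\in X$ satisfies $f_\alpha(\sigma)\in Z_\sigma$ for all $\sigma<\kappa$. If each $Z_\sigma$ were bounded in $\kappa$, the function $\sigma\mapsto\sup(Z_\sigma)+1$ would dominate $\kappa^+$ terms of the sequence.

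If (2) failed, then, since the functions $f_\beta$ are increasing, $\eta\mapsto g(\min(Z\setminus\eta))+1$ would dominate $f_\beta$ for every $\beta\in X$.
\end{proof}

A pair $\alpha<\beta$ must somehow be told which coordinate to use. For this we label the ordinals below $\kappa^+$ by means of disjoint stationary sets and read the labels along a walk, a device taken from \cite{T87}. Each label will name both a coordinate $\sigma$ and a prediction of $f_\beta(\sigma)$. The point of the prediction is that a walk carries only finitely many labels, and these cannot be correct at large coordinates for infinitely many $\beta$ at once.

\begin{proof}[Proof of Theorem \ref{small}]
Using $\mathfrak b_\kappa=\kappa^+$, fix a sequence $\langle f_\alpha\mid\alpha<\kappa^+\rangle$ as in Lemma \ref{unbounded}. Split $\{\delta<\kappa^+\mid\cf(\delta)=\kappa\}$ into $\kappa$ many stationary sets, so as to obtain a function $h:\kappa^+\to\kappa\times\kappa$ which takes each of the values in $\kappa\times\kappa$ on stationarily many ordinals of cofinality $\kappa$. Join $\alpha<\beta<\kappa^+$ by an edge if and only if
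\begin{enumerate}
\item[(a)] $f_\beta\lex f_\alpha$,
\end{enumerate}
and there is a pair $(\sigma,\tau)\in h[\Tr(\alpha,\beta)]$, to be called a \emph{witness}, such that
\begin{enumerate}
\item[(b)] $f_\beta(\sigma)=\tau$, and
\item[(c)] $\rho_1(\alpha,\beta)<f_\beta(f_\alpha(\sigma))$.
\end{enumerate}

\smallskip
\textbf{The graph is pervasive.} By Lemma \ref{lexlemma}(2), it is enough to find an edge between sets $X$ and $Y$ of size $\kappa^+$ such that $f_\beta\lex f_\alpha$ for all $\alpha\in X$ and $\beta\in Y$. Lemma \ref{unbounded}(1) gives a $\sigma<\kappa$ and an unbounded $Z\subseteq\kappa$ for which all the sets
$$X_\xi=\{\alpha\in X\mid f_\alpha(\sigma)=\xi\}\qquad(\xi\in Z)$$
have size $\kappa^+$. Shrinking $Y$ without reducing its size, we may assume that $f_\beta(\sigma)$ has the same value $\tau$ for all $\beta\in Y$.

The ordinals $\delta<\kappa^+$ satisfying $\sup(X_\xi\cap\delta)=\delta$ for every $\xi\in Z$ form a club. Choose one with $\cf(\delta)=\kappa$ and $h(\delta)=(\sigma,\tau)$. Since $|\delta|=\kappa$, we may shrink $Y$ once more, again without reducing its size, so that $\delta<\min Y$ and $\varepsilon(\delta,\beta)$ has the same value $\varepsilon$ for all $\beta\in Y$. For each $\xi\in Z$ choose $\alpha_\xi\in X_\xi$ with $\varepsilon<\alpha_\xi<\delta$, and let $g(\xi)=\rho_1(\alpha_\xi,\delta)$. Applying Lemma \ref{unbounded}(2) to $Y$, we obtain $\xi\in Z$ and $\beta\in Y$ with $g(\xi)<f_\beta(\xi)$.

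The pair $\alpha_\xi<\beta$ satisfies (a). By Lemma \ref{walks}(2) we have $\delta\in\Tr(\alpha_\xi,\beta)$, whence $(\sigma,\tau)\in h[\Tr(\alpha_\xi,\beta)]$. Clause (b) holds by the choice of $\tau$, and clause (c) holds because
$$\rho_1(\alpha_\xi,\beta)=\rho_1(\alpha_\xi,\delta)=g(\xi)<f_\beta(\xi)=f_\beta(f_{\alpha_\xi}(\sigma)).$$
So $\{\alpha_\xi,\beta\}$ is an edge.

\smallskip
\textbf{The graph has no clique of order type $\kappa+\omega$.} Suppose that $A\cup B$ is a clique, where $A<B$, $\otp(A)=\kappa$ and $\otp(B)=\omega$. Let $\delta=\sup A$, so that $\cf(\delta)=\kappa$. Removing the least element of $B$, we may assume that $\delta<\min B$. As $B$ is countable and $\kappa$ is regular and uncountable, there is a $\zeta<\kappa$ such that
\begin{enumerate}
\item[(i)] $h[\Tr(\delta,\beta)]\subseteq\zeta\times\kappa$ for every $\beta\in B$, and
\item[(ii)] whenever $\zeta\leq\sigma<\kappa$, the values $f_\beta(\sigma)$ $(\beta\in B)$ are distinct.
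\end{enumerate}
Clause (a) holds for all pairs from $A$. By Lemma \ref{lexlemma}(1), then, there is an $s:\zeta\to\kappa$ with $f_\alpha\restriction\zeta=s$ for all sufficiently large $\alpha\in A$. The ordinal
$$\eta=\sup\{f_\beta(s(\sigma))\mid\beta\in B,\ \sigma<\zeta\}$$
is less than $\kappa$. Using Lemma \ref{walks}(1), fix an $\alpha\in A$ so large that $f_\alpha\restriction\zeta=s$, that $\rho_1(\alpha,\delta)>\eta$, and that $\alpha>\varepsilon(\delta,\beta)$ for every $\beta\in B$.

For each $\beta\in B$ let $(\sigma_\beta,\tau_\beta)$ be a witness for the edge $\{\alpha,\beta\}$. We must have $\sigma_\beta\geq\zeta$, since otherwise (c) and Lemma \ref{walks}(2) would give
$$\eta<\rho_1(\alpha,\delta)=\rho_1(\alpha,\beta)<f_\beta(f_\alpha(\sigma_\beta))=f_\beta(s(\sigma_\beta))\leq\eta.$$
By (i), the witness does not lie in $h[\Tr(\delta,\beta)]$. But $\Tr(\alpha,\beta)=\Tr(\delta,\beta)\cup\Tr(\alpha,\delta)$, so it lies in $h[\Tr(\alpha,\delta)]$. This set is finite and does not depend on $\beta$. Hence two distinct $\beta,\beta'\in B$ have the same witness $(\sigma,\tau)$. Now (b) gives $f_\beta(\sigma)=\tau=f_{\beta'}(\sigma)$ with $\sigma\geq\zeta$, contradicting (ii).
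\end{proof}

The three constructions together cover every case.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\kappa=\mu^+$.

\textbf{Case 1: $2^\mu>\kappa$.} The graph of Lemma \ref{sierpinski} is pervasive and has no clique of order type $\kappa$.

\textbf{Case 2: $2^\mu=\kappa$ and $\mathfrak b_\kappa>\kappa^+$.} Take the coloring $c$ of Theorem \ref{large}, and let the edges be the pairs of color $0$. Given $X$ and $Y$ of size $\kappa^+$, choose $A\subseteq X$ of order type $\kappa$ and then $B\subseteq Y$ of size $\mu$ with $A<B$. The color $0$ occurs between $A$ and $B$, so the graph is pervasive. A set of order type $\kappa+\mu$ is itself of the form $A\cup B$ with $A$ and $B$ as in that theorem. It contains a pair of color $1$ and is therefore not a clique.

\textbf{Case 3: $\mathfrak b_\kappa=\kappa^+$.} The graph of Theorem \ref{small} is pervasive and has no clique of order type $\kappa+\omega\leq\kappa+\mu$.
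\end{proof}

For limit ordinals, the unbalanced partition relations that can hold at $\omega_2$ are thus exactly those which Erd\H{o}s and Rado obtained from $\CH$.

\begin{corollary}
Let $\alpha$ be a limit ordinal. If $\alpha\leq\omega_1$, then $\CH$ implies $\omega_2\to(\omega_2,\alpha)^2$. If $\alpha>\omega_1$, then $\omega_2\not\to(\omega_2,\alpha)^2$.
\end{corollary}

\begin{proof}
Combine Proposition \ref{ER} with the case $\mu=\omega$ of Theorem \ref{main}.
\end{proof}

The first two cases of the proof also yield a necessary condition for the balanced relation: if $\omega_2\to(\omega_1+\omega)^2_2$, as happens under the hypotheses of Proposition \ref{FH}, then $\CH$ holds and $\mathfrak b_{\omega_1}=\omega_2$. It is precisely this unbounded family which then defeats the unbalanced relation.

The pigeonhole step in Theorem \ref{small} needs $B$ to be infinite, and we make no assertion about the goals $\omega_1+n$ with $2\leq n<\omega$. Two other features of the proof invite further study. One is that Theorem \ref{small} uses the edges within $A$, whereas Theorem \ref{large} uses only those between $A$ and $B$. The other is that for uncountable $\mu$, only Case 2 needs a summand longer than $\omega$.

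\begin{question}
Does $\CH$ imply that some graph on $\omega_2$ has neither an independent set of size $\omega_2$ nor sets $A<B$, of order types $\omega_1$ and $\omega$, with every element of $A$ joined to every element of $B$?
\end{question}

\begin{question}
Is $\omega_3\to(\omega_3,\omega_2+\omega)^2$ consistent?
\end{question}

\end{document}
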